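\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem*{note}{Note}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Relaxation of the Lieb--Liniger gas]
{Relaxation of the Lieb--Liniger gas to generalized Gibbs states}
\author{Claude}
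\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the repulsive Lieb--Liniger gas on a large circle relaxes to a generalized Gibbs state. For all but countably many couplings, and for every self-averaging initial state of bounded energy density, the local state at most times maximizes the entropy subject to the initial values of the conserved charges. The proof rests on the algebraic independence of the internal energies as functions of the coupling.
\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

The eigenfunctions of the Bose gas on a circle with repulsive contact interaction were found by Lieb and Liniger \cite{LL}. They are labeled by the minima of the convex functions of Yang and Yang \cite{YY}, and Dorlas showed that they form an orthogonal basis \cite{Dor}. Their norms are given by Gaudin's determinant \cite{Gau}, as was proved by Korepin \cite{Kor} and, recently, by van Diejen via Hall--Littlewood polynomials \cite{vD}. Slavnov extended the norm formula to scalar products \cite{Sla}.

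With a normalized eigenbasis at hand, one would like to know what the gas does at long times. Experiment shows that it fails to thermalize \cite{KWW}. Rigol, Dunjko, Yurovsky and Olshanii conjectured that an integrable system relaxes instead to a \emph{generalized Gibbs state}, which maximizes the entropy subject to all its conservation laws \cite{RDYO}. For the Lieb--Liniger gas this conjecture is supported by extensive nonrigorous calculations \cite{CE,DWBC,GA1,EMP}. The proofs known to us concern noninteracting systems, see \cite{GEF,IM} and references therein. The usual argument for an interacting system takes three things for granted: that the spectrum has no accidental degeneracies or resonances, that the initial state fixes the distribution of the Bethe roots, and that this distribution fixes the local state of an eigenfunction \cite{CCR}.

In this paper we prove the conjecture for the Lieb--Liniger gas at arbitrary density and for all repulsive couplings outside a countable set, with the long-time limit taken before the thermodynamic limit. On the way we determine all algebraic relations among the energy levels, viewed as functions of the coupling: there are none beyond those imposed by Galilean symmetry and reflection.

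Section \ref{sec2} states the result on the spectrum (Theorem \ref{indep:thm}) and the result on relaxation (Theorem \ref{relax:thm}). The former is proved in Section \ref{sec3}, by applying Ax's transcendence theorem to the Bethe equations. The latter is proved in Section \ref{sec4}. There we construct a complete family of charges whose densities have finite range and are bounded by the local particle number. Next we expand the local state of an eigenfunction in minors of the Gaudin matrix and show that the expansion converges. This identifies the local limit of the diagonal ensemble as a maximizer of the entropy, and the spectral result transfers that property to the time evolution.

\begin{remark}
The theorem has three limitations. It gives no bound on the relaxation time, so the opposite order of limits is not covered. The countable exceptional set is not explicit. Finally, we do not prove that the maximizer of the entropy is unique; convergence to one explicit maximizer is obtained under an additional hypothesis, which we verify for a gas released from a lattice.
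\end{remark}

\begin{remark}
Charges with the eigenvalues used below were proposed in \cite{EMP} by a formal continuum limit of the $q$-boson model (see also \cite{PK}). Our construction uses the continuation of wave functions across the walls, an idea of Gutkin and Sutherland \cite{GS}. The series of Section \ref{series:sec} extends one derived in \cite[Eq.~(4.12)]{KKMST} for the ground state. Related series for arbitrary eigenstates, and their bearing on generalized thermalization, appear in \cite{Poz,GA2}. The proof of Lemma \ref{dipole:lem} adapts Onsager's smearing argument \cite{Ons}. The estimate \eqref{variance} is of the standard type of \cite{Rei,Sho}. For free fermions, an arithmetic proof of nondegeneracy was put to a similar use in \cite{ST}.
\end{remark}

\begin{note}
Empty products and determinants equal $1$. All density matrices and all local observables are understood to commute with the particle number. Finite measures on $\R$ carry the weak topology defined by the bounded continuous functions.
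\end{note}

\section{Main results}\label{sec2}

\subsection{Bethe eigenfunctions}
Let $c>0$ and $\Omega_n:=\{x\in\R^n\mid x_1<\cdots<x_n\}$. The Fock space of an interval $J$ is $\F(J):=\bigoplus_{n\geq 0}L^2(\Omega_n\cap J^n)$, so that $\F(J\cup J')=\F(J)\otimes\F(J')$ for adjacent intervals. We write $\sN_J$ for the number operator and $\sH_J$ for the operator with quadratic form
\begin{equation*}
\sum_{j\le n}\int|\partial_jg|^2\,\dd x+c\sum_{j<n}\int_{x_j=x_{j+1}}|g|^2\prod_{l\neq j}\dd x_l,\qquad g\in H^1(\Omega_n\cap J^n).
\end{equation*}
Taking $J=[0,L]$ and imposing $g(0,x_2,\dots,x_n)=g(x_2,\dots,x_n,L)$ yields the Lieb--Liniger Hamiltonian $\sH=-\sum_j\partial_j^2+2c\sum_{j<l}\delta(x_j-x_l)$ on the circle. It commutes with the particle number $\sN$ and the total momentum $\sP$.

For tuples $u,v$ of complex numbers we put
\begin{gather*}
h(u,v):=\prod_{a,b}(u_a-v_b+\ii c),\qquad f(u,v):=\prod_{a,b}\frac{u_a-v_b+\ii c}{u_a-v_b},\\
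\Delta(u):=\prod_{a<b}(u_a-u_b),\qquad \Delta_c(u):=\prod_{a<b}(u_a-u_b+\ii c),\qquad C(u):=\frac{\Delta_c(u)}{\Delta(u)} .
\end{gather*}
The Bethe function
\begin{equation*}
\psi_u(x):=\sum_{\pi\in S_n}C(\pi u)\,e^{\ii\langle \pi u,x\rangle}\qquad(u\in\C^n,\ x\in\R^n)
\end{equation*}
is entire and symmetric in $u$. For each $N$-element set $I\subset\Z+\frac{N+1}{2}$, the equations
\begin{equation}\label{bethe}
Lk_j+\sum_{l=1}^N2\arctan\frac{k_j-k_l}{c}=2\pi I_j\qquad(1\le j\le N)
\end{equation}
have a unique solution $k\in\R^N$, the \emph{Bethe root}. It has distinct entries and is real analytic in $c$. The corresponding functions $\psi_k$ form an orthogonal basis of the $N$-particle space on the circle, with $\sP\psi_k=\sum_jk_j\psi_k$ and $\sH\psi_k=\sum_jk_j^2\psi_k$ \cite{LL,YY,Dor}. We write $|k\rangle:=\psi_k/\|\psi_k\|$ and
\begin{equation*}
\rho_k:=\frac1L\sum_{j=1}^N\delta_{k_j}.
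\end{equation*}

\subsection{Algebraic independence of the energy levels}
A bar denotes the arithmetic mean, so $\bar k=2\pi\bar I/L$ by \eqref{bethe}. The \emph{shape} of $I$ is its class modulo integer translations and the reflection $I\mapsto-I$. The \emph{internal energy}
\begin{equation*}
W_I(c):=\sum_{j=1}^N(k_j-\bar k)^2 ,
\end{equation*}
which is the eigenvalue of $\sH-\sP^2/N$, depends on $I$ only through its shape.

\begin{theorem}[Algebraic Independence]\label{indep:thm}
For fixed $N\geq2$ and $L>0$, the internal energies of the different shapes are algebraically independent over the field $\C(c)$.
\end{theorem}

Two sets with the same shape and the same mean are either equal or mirror images, $I^*=2\bar I-I$. The set $I^*$ is admissible iff $2\bar I\in\Z$, and its Bethe root is then $k^*=2\bar k-k$. A nonzero analytic function has countably many zeros, so the theorem has the following consequence.

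\begin{corollary}[Absence of Resonances]\label{res:cor}
For all but countably many $c>0$, the internal energies of the different shapes are linearly independent over $\Q$. In particular, every joint eigenspace of $\sH$ and $\sP$ in the $N$-particle space is spanned by a single $\psi_k$ or by a pair $\psi_k,\psi_{k^*}$.
\end{corollary}

\subsection{Charges and generalized Gibbs states}
If $O$ acts on $\F([0,\ell])$ with $\ell<L$, we write $O(a)$ for its copy acting on the arc $[a,a+\ell]$ of the circle, and $\bar O:=L^{-1}\int_0^LO(a)\,\dd a$.

\begin{proposition}[Charges of Finite Range]\label{charge:prp}
For every $t>0$ there is an operator $q_t$ on $\F([0,1+t])$, given by \eqref{qdef}, whose norm on the $n$-particle space is at most $2n$, and such that for all $L>1+t$ and all Bethe roots
\begin{equation*}
\bar q_t\,\psi_k=\hat\rho_k(t)\,\psi_k,\qquad\text{where}\quad\hat\rho(t):=\int e^{\ii tx}\,\dd\rho(x).
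\end{equation*}
\end{proposition}

A \emph{homogeneous state} $\omega$ of the infinite gas is a family of density matrices $\omega_\ell$ on $\F([0,\ell])$, $\ell>0$, such that $\omega_{\ell+\ell'}$ has the marginals $\omega_\ell$ and $\omega_{\ell'}$, and such that $\tr\omega_\ell(\sN_{[0,\ell]}+\sH_{[0,\ell]})<\infty$. Its \emph{specific entropy} is
\begin{equation*}
s(\omega):=\lim_{n\to\infty}\frac{S(\omega_n)}{n}=\inf_{n\in\mathbb{N}}\frac{S(\omega_n)}n,\qquad S(\gamma):=-\tr\gamma\log\gamma .
\end{equation*}
It is an affine function of $\omega$, cf.\ \cite{Weh}. For a finite measure $\rho$, let $\mathcal E(\rho)$ be the set of homogeneous states with $\tr\omega_{1+t}q_t=\hat\rho(t)$ for all $t>0$. A \emph{generalized Gibbs state for $\rho$} is a maximizer of $s$ on $\mathcal E(\rho)$.

\subsection{Relaxation}
Given a state $\sigma$ on the circle (a unit vector or a density matrix), its \emph{local state} $\sigma_{[\ell]}$ is the density matrix on $\F([0,\ell])$ with $\tr\sigma_{[\ell]}O=\tr\sigma\bar O$. If $\sigma$ is invariant under rotations, this is simply its reduced density matrix. A sequence of states on circles of length $L\to\infty$ \emph{converges locally} to $\omega$ if $\sigma_{[\ell]}\to\omega_\ell$ in trace norm for every $\ell$. We call the sequence \emph{admissible} if
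\begin{itemize}
\item it has bounded energy density: $\tr\sigma(\sN+\sH)\le BL$ for some constant $B$;
\item it is self-averaging: for every $\ell$ and every bounded $O$ on $\F([0,\ell])$ there is a number $o$ such that $\tr\sigma(\bar O-o)^*(\bar O-o)\to0$.
\end{itemize}
We regard the Bethe root as a random variable with distribution $\langle k|\sigma|k\rangle$, and measure its asymmetry by
\begin{equation*}
\operatorname{as}(k):=\sup_{0<t\le1}\Bigl|\sum_j\sin t(k_j-\bar k)\Bigr| .
\end{equation*}

\begin{theorem}[Relaxation to Generalized Gibbs States]\label{relax:thm}
Fix a sequence of lengths $L_N\to\infty$. For all $c>0$ outside a countable set, the following holds for every admissible sequence of $N$-particle vectors $\Psi_N$ on the circles of length $L_N$.
\begin{enumerate}
\item[(i)] There is a finite measure $\rho$ with $\hat\rho(t)=\lim_N\langle\Psi_N,\bar q_t\Psi_N\rangle$ for all $t>0$, and $\rho_k\to\rho$ in probability. The convergent series \eqref{series} defines a generalized Gibbs state $\Gamma(\rho)$ for $\rho$.
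\item[(ii)] There are sets of times $\mathcal T_N\subset[0,\infty)$ with
\begin{equation*}
\lim_{N\to\infty}\liminf_{T\to\infty}\frac{|\mathcal T_N\cap[0,T]|}{T}=1
\end{equation*}
such that, for any choice of $\tau_N\in\mathcal T_N$, every subsequence of $e^{-\ii\tau_N\sH}\Psi_N$ has a further subsequence converging locally to a generalized Gibbs state for $\rho$.
\item[(iii)] Suppose in addition that the largest probability of a single shape tends to $0$, and that $\operatorname{Prob}\bigl(2\bar I\in\Z,\ 0<\operatorname{as}(k)\le M\bigr)\to0$ for every $M$. Then the sets $\mathcal T_N$ can be chosen so that $e^{-\ii\tau_N\sH}\Psi_N$ converges locally to $\Gamma(\rho)$.
\end{enumerate}
\end{theorem}

Parts (i) and (ii) apply, for instance, to the constant wave functions at fixed density $N/L_N$, which give the quench from the free condensate studied in \cite{DWBC}. All three parts apply to a gas released from a lattice.

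\begin{corollary}[Release from a Lattice]\label{mott:cor}
Let $L_N=N$ and $\Psi_N(x)=\prod_j\varphi(x_j-j+1)$, with $\varphi\in C_c^\infty(0,1)$ real and normalized. For all but countably many $c$, the conclusion of Theorem \ref{relax:thm} \emph{(iii)} holds.
\end{corollary}

\section{Proof of the algebraic independence}\label{sec3}

We use Ax's theorem \cite{Ax}: \emph{if $d\geq1$ and the germs $y_1,\dots,y_d$ of holomorphic functions of one variable are linearly independent over $\Q$ modulo constants, then $\C(y_1,\dots,y_d,e^{y_1},\dots,e^{y_d})$ has transcendence degree at least $d+1$ over $\C$.}

Take sets $I^1,\dots,I^M$ of different shapes, with centered Bethe roots $\kappa^\mu_j(c):=k^\mu_j-\bar k^\mu$, and write $\kappa^\mu_{jl}:=\kappa^\mu_j-\kappa^\mu_l$. Let $V_\mu$ be the $\Q$-span of $\kappa^\mu_1,\dots,\kappa^\mu_N$ modulo constants. It is nonzero, since for constant $\kappa^\mu$ the equation \eqref{bethe} for the largest entry cannot hold for all $c$. Choose a basis $y=(y_1,\dots,y_d)$ of $\sum_\mu V_\mu$ among the $\kappa^\mu_j$. Each $\kappa^\mu_j$ is then a real affine function of $y$. By \eqref{bethe},
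\begin{equation}\label{expbethe}
e^{\ii L\kappa^\mu_j}=-e^{-\ii L\bar k^\mu}\prod_{l=1}^N\frac{\kappa^\mu_{jl}+\ii c}{\kappa^\mu_{jl}-\ii c}\in\C(c,y).
\end{equation}
Ax's theorem, applied to $\ii Ly$, therefore shows that $c,y_1,\dots,y_d$ are algebraically independent. It remains to find the linear relations. Fix $c_0>0$ such that any two of the functions $\kappa^\mu_{jl}$ that agree at $c_0$ agree identically.

\begin{lemma}[Linear Relations]\label{lin:lem}
For integers $n^\mu_j$, the function $\sum_{\mu,j}n^\mu_j\kappa^\mu_j$ is constant iff
\begin{equation}\label{measure}
\sum_{\mu,j,l}n^\mu_j\bigl(\delta_{\kappa^\mu_{jl}(c_0)}-\delta_{-\kappa^\mu_{jl}(c_0)}\bigr)=0 .
\end{equation}
\end{lemma}

\begin{proof}
If the function is constant, then by \eqref{expbethe} so is the product of the factors $\bigl((\kappa^\mu_{jl}+\ii c)/(\kappa^\mu_{jl}-\ii c)\bigr)^{n^\mu_j}$. This remains true when $c$ and $y$ are treated as independent variables. Substituting $y=y(c_0)$ and counting zeros and poles in $c$ gives \eqref{measure}. Conversely, by the choice of $c_0$, the identity \eqref{measure} implies the same identity at every $c$. Integrating $\arctan(x/c)$ against it and using \eqref{bethe} shows that the function is constant.
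\end{proof}

\begin{lemma}[Distinct Differences]\label{diff:lem}
If $\mu\neq\mu'$, then $\kappa^\mu(c_0)$ and $\kappa^{\mu'}(c_0)$ have no nonzero difference of entries in common.
\end{lemma}

\begin{proof}
Otherwise these two sets have translates $A$ and $A'$ that share two points. Let $\chi$ be the counting measure of $A$ minus that of $A'$. We claim that $\chi$ is odd about the midpoint of any two shared points. Place the origin so that these points are $\pm a$. The equality of the two differences holds identically in $c$, so it is a linear relation. For this relation \eqref{measure} reads
\begin{equation*}
(\delta_a-\delta_{-a})*(\chi+\check\chi)=0,
\end{equation*}
where $\check\chi$ is the reflection of $\chi$. Since the support is finite, $\chi+\check\chi=0$, as claimed.

If $N=2$, then $A=A'$. If $N>2$, choose a third point $p\in A$. By the claim, $A'$ contains $p$ or $-p$. Replacing $I^{\mu'}$ by $-I^{\mu'}$ if necessary, we may assume that $p\in A'$. Then $\chi$ is odd both about $0$ and about $(a+p)/2\neq0$. Hence it is periodic, and so it vanishes. Thus $A=A'$ in all cases. By \eqref{bethe}, $I^\mu$ and $I^{\mu'}$ then have the same shape, a contradiction.
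\end{proof}

By Lemma \ref{diff:lem}, the contributions of different $\mu$ to \eqref{measure} have disjoint supports. By Lemma \ref{lin:lem}, every linear relation therefore splits into relations for the individual $\mu$. So the sum $\sum_\mu V_\mu$ is direct, and $y$ is a union of bases of the $V_\mu$. The functions $W_{I^\mu}=\sum_j(\kappa^\mu_j)^2$ are thus nonconstant polynomials in disjoint subsets of the variables $y_a$, which are algebraically independent over $\C(c)$. This proves Theorem \ref{indep:thm}.\qed

\section{Proof of the relaxation theorem}\label{sec4}

Up to Section \ref{time:sec} the coupling $c>0$ is arbitrary.

\subsection{Preliminaries}
For $x\in\R^p$ and $z\in\R^{n-p}$, the definition of $\psi_u$ gives
\begin{equation}\label{split}
\psi_u(x,z)=\sum_{u=\kappa\sqcup\lambda,\ |\kappa|=p}\psi_\kappa(x)\,f(\kappa,\lambda)\,\psi_\lambda(z).
\end{equation}
We shall also use the Plancherel theorem for the repulsive gas on the line \cite{Gau,HO}: \emph{the transform $\tilde g(u):=\int_{\Omega_n}g\,\psi_{-u}\,\dd x$ maps $L^2(\Omega_n)$ unitarily onto the symmetric functions in $L^2\bigl(\R^n,\dd u/((2\pi)^nn!\,|C(u)|^2)\bigr)$.}

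\begin{lemma}[Energy Bounds]\label{energy:lem}
Let $J$ be a bounded interval, and let $\mathcal K$ be the convex set of density matrices on $\F(J)$ with $\tr\gamma(\sN_J+\sH_J)\le E$. Then $\mathcal K$ is compact in trace norm, $S$ is continuous on $\mathcal K$, and $\tr\gamma\,\sN_J1_{\sN_J>M}\to0$ uniformly on $\mathcal K$ as $M\to\infty$.
\end{lemma}

\begin{proof}
Comparison with $c=0$ shows that $\tr e^{-\beta(\sN_J+\sH_J)}<\infty$ for all $\beta>0$. The first two assertions are standard consequences of this \cite{Weh}. For the third, divide $J$ into $j$ cells of length $r$ and put $m:=\lceil1/(cr)\rceil$. Consider the symmetrically extended wave function $g$ as a function of one particle. On a cell containing at least $m$ other particles, at positions $x_l$,
\begin{equation*}
\int|g|^2\le\frac{2r}{m}\sum_l|g(x_l)|^2+2r^2\int|g'|^2\le2r^2\Bigl(c\sum_l|g(x_l)|^2+\int|g'|^2\Bigr).
\end{equation*}
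So the expected number of particles in cells with more than $m$ particles is at most $2r^2E$. Hence $\tr\gamma(\sN_J-jm)_+\le2r^2E$, and $r$ can be taken arbitrarily small.
\end{proof}

In particular $\gamma\mapsto\tr\gamma q_t$ is continuous on $\mathcal K$ when $J=[0,1+t]$. If $\tr\sigma(\sN+\sH)\le BL$, then the lemma applies to $\sigma_{[\ell]}$ with $E=B\ell$. Every sequence of bounded energy density thus has a subsequence converging locally to a homogeneous state.

\subsection{Construction of the charges}
For $g\in L^2(\Omega_n)$ and $x\in\R^n$ let
\begin{equation*}
\sE g(x):=\int\frac{\tilde g(u)\psi_u(x)}{n!\,|C(u)|^2}\frac{\dd u}{(2\pi)^n}=\int\frac{\tilde g(u)}{C(-u)}e^{\ii\langle u,x\rangle}\frac{\dd u}{(2\pi)^n}.
\end{equation*}
By the Plancherel theorem, $\sE g$ extends $g$, and $\sE$ is an isomorphism onto the space $\mathcal B_n$ of all $F\in L^2(\R^n)$ whose Fourier transform is $C(u)$ times a symmetric function. If all variables of $F\in\mathcal B_n$ are frozen except for $n'$ consecutive ones, the result lies in $\mathcal B_{n'}$ for almost all frozen values. Indeed, the remaining factors of $C(u)$ are symmetric in those $n'$ variables.

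\begin{lemma}[Locality of the Continuation]\label{local:lem}
Let $J$ be an open interval. If $F\in\mathcal B_n$ vanishes on $\Omega_n\cap J^n$, then it vanishes on $J^n$.
\end{lemma}

\begin{proof}
For $\Phi\in C_c^\infty(J^n)$ we have $\int\Phi F=\int_{\Omega_n}\Phi^\sharp F$, where
\begin{equation*}
\Phi^\sharp(y):=\sum_{\pi\in S_n}\int\frac{C(\pi u)}{C(u)}\Bigl(\int\Phi(x)e^{\ii\langle\pi u,x\rangle}\dd x\Bigr)e^{-\ii\langle u,y\rangle}\frac{\dd u}{(2\pi)^n}.
\end{equation*}
The quotient is a product of factors $(u_a-u_b-\ii c)/(u_a-u_b+\ii c)$ with $a<b$. With the other variables real, it is bounded and holomorphic for $\im u_1>0$, and also for $\im u_n<0$. Shifting these two contours shows that $\Phi^\sharp(y)=0$ unless $y_1>\inf J$ and $y_n<\sup J$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{charge:prp}]
For $g\in L^2(\Omega_n\cap J^n)$, let $Q^J_tg$ be the restriction of $\sum_j\sE g(\,\cdot+te_j)$ to $\Omega_n\cap J^n$, where $e_1,\dots,e_n$ is the standard basis. This operator is a compression of the multiplier $\sum_je^{\ii tu_j}$, so its norm is at most $n$. Define
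\begin{equation}\label{qdef}
q_t:=Q_t^{[0,1+t]}-1_{\F([0,1])}\otimes Q_t^{[1,1+t]} .
\end{equation}
The norm bound is clear. Write $x=(x',x'')$, with $x'$ comprising the coordinates in $[0,1]$. By Lemma \ref{local:lem} for the interval $(1,\infty)$, the functions $(\sE g)(x',\cdot)$ and $\sE(g(x',\cdot))$ agree when all their arguments exceed $1$. Hence
\begin{equation}\label{qaction}
(q_tg)(x)=\sum_{j:\,x_j<1}\sE g(x+te_j).
\end{equation}

For real distinct $\kappa$, the function $\psi_\kappa$ is a locally uniform limit of wave packets in $\mathcal B_n$. Lemma \ref{local:lem} thus gives $\sE(1_{J^n}\psi_\kappa)=\psi_\kappa$ on $J^n$ for bounded $J$. Choose the coordinates on the circle in $[a,a+L)$. Then \eqref{split} and \eqref{qaction} show that
\begin{equation*}
q_t(a)\psi_k(x)=\sum_{j:\,a\le x_j<a+1}\psi_k(x+te_j).
\end{equation*}
By \eqref{expbethe}, $\psi_k(x_1,\dots,x_N)=\psi_k(x_2,\dots,x_N,x_1+L)$ on all of $\R^N$. So the term belonging to a given particle does not depend on $a$. Integration over $a$ gives $\sum_j\psi_k(x+te_j)=L\hat\rho_k(t)\psi_k(x)$.
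\end{proof}

\subsection{Expansion in minors of the Gaudin matrix}\label{series:sec}
Put
\begin{equation*}
K(x):=\frac{2c}{x^2+c^2},\qquad \mathsf e(z):=\frac{\ii}{z}-\frac{\ii}{z+\ii c}.
\end{equation*}
For $n$-tuples $w,\alpha$ and an $r$-tuple $\mu$, write $\Lambda:=(\alpha,\mu)$ and
\begin{equation}\label{X}
X(w|\alpha;\mu):=\frac{h(w,\alpha)}{(\ii c)^n\Delta_c(w)\Delta_c(-\alpha)}\det\bigl[\,\mathsf e(w_b-\Lambda_j)\ \big|\ {-K(\mu_l-\Lambda_j)}\,\bigr].
\end{equation}
The rows are indexed by $j\le n+r$, and the columns by $b\le n$ and $l\le r$. We omit $\mu$ when $r=0$.

To a finite measure $\rho$ we associate $\nu:=\rho/(1+K*\rho)$ and the Fredholm determinant $\det(1-K\nu)$ of the kernel $K(x-y)$ on $L^2(\nu)$. For $\phi\in C_c^\infty(\Omega_p\cap(0,\ell)^p)$, with $\hat\phi(u):=\int\phi(x)e^{-\ii\langle u,x\rangle}\dd x$, we define
\begin{multline}\label{series}
(\Gamma_\ell(\rho)\phi)(x):=\frac1{\det(1-K\nu)}\sum_{s,r\geq0}\frac1{p!\,s!^2\,r!}\int\dd\nu^p(\kappa)\,\dd\nu^s(\lambda)\,\dd\nu^r(\mu)\,\frac{\psi_\kappa(x)}{C(\kappa)}\\
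\times\int_{(\R+\ii c/2)^{p+s}}\hat\phi(u)\,e^{\ii\ell\sum_a(\lambda_a-v_a)}\,X(\lambda|v)\,X(u,v|\kappa,\lambda;\mu)\,\frac{\dd u\,\dd v}{(2\pi)^{p+s}} .
\end{multline}
Let $\mathcal R_{\ell,B}$ be the closure of the set of all $\rho_k$, with arbitrary $N$ and $L>\ell$, that satisfy $\int(1+x^2)\,\dd\rho_k\le B$. This set is compact.

\begin{proposition}[Local State of an Eigenfunction]\label{gamma:prp}
For $\rho\in\mathcal R_{\ell,B}$ the series \eqref{series} converges and defines a density matrix $\Gamma_\ell(\rho)$ on $\F([0,\ell])$. The map $\Gamma_\ell$ is continuous on $\mathcal R_{\ell,B}$ for the trace norm, and the local state of $|k\rangle$ is $\Gamma_\ell(\rho_k)$.
\end{proposition}

In this subsection we verify the last assertion. For a Bethe root $k$ put
\begin{gather*}
\frac1{y_j}:=L+\sum_{l}K(k_j-k_l),\qquad G_{jl}:=\frac{\delta_{jl}}{y_j}-K(k_j-k_l),\\
\mathfrak a(z):=e^{\ii Lz}\prod_l\frac{z-k_l-\ii c}{z-k_l+\ii c},\qquad m_j(z):=\mathsf e(z-k_j)-\mathfrak a(z)\,\mathsf e(z-k_j-\ii c).
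\end{gather*}
Thus $G$ is the Gaudin matrix, $m_j(k_l)=G_{jl}$, and $\nu=\sum_jy_j\delta_{k_j}$ for $\rho=\rho_k$. Slavnov's formula \cite{Sla}, \cite[Eq.~(2.16)]{KKMST}, written for the coordinate wave functions (cf.\ \cite{KBI}), states that for all $u\in\C^N$
\begin{equation}\label{slavnov}
Y(u):=\int_{\Omega_N\cap[0,L]^N}\overline{\psi_k}\,\psi_u\,\dd x=\frac{h(u,k)\det[m_j(u_b)]}{(\ii c)^N\Delta(k)\Delta(-u)} .
\end{equation}
At $u=k$ this is the norm formula $\|\psi_k\|^2=|C(k)|^2\det G$. Letting $L\to\infty$ along Bethe roots that tend to $v\in\R^s$, we obtain for $\im\lambda_b>0$
\begin{equation*}
Z(v|\lambda):=\int_{\Omega_s\cap(0,\infty)^s}\psi_{-v}\psi_\lambda\,\dd x=\frac{h(\lambda,v)\det[\mathsf e(\lambda_b-v_a)]}{(\ii c)^s\Delta(v)\Delta(-\lambda)}=C(\lambda)C(-v)X(\lambda|v).
\end{equation*}
This is a polynomial of degree less than $s$ in each $v_a$, divided by $\prod_{a,b}(\lambda_b-v_a)$. Its residue at $v_a=\lambda_b$ is $-\ii f(\lambda_b,v')f(\lambda',\lambda_b)Z(v'|\lambda')$, where the primes indicate that $v_a$ and $\lambda_b$ are omitted.

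Let $\gamma$ be the local state of $|k\rangle$. By \eqref{split},
\begin{equation}\label{gammaT}
(\gamma\phi)(x)=\sum_{\kappa\subset k,\ |\kappa|=p}\psi_\kappa(x)\,f(\kappa,k\setminus\kappa)\,\frac{T(k\setminus\kappa)}{Y(k)},
\end{equation}
where $T(\xi):=\int\phi(x)\,\overline{\psi_k(x,z)}\,\psi_\xi(z)\,\dd x\,\dd z$, with $z$ ranging over $\Omega_{N-p}\cap(\ell,L)^{N-p}$.

\smallskip
\emph{Step 1: residues.} Let $\xi$ have distinct entries with $0<\im\xi_b\le c/4$. We apply the Plancherel theorem to $1_{[0,L]^N}\psi_k$ and $\phi(x)1_{z_1>\ell}\psi_\xi(z)$, and transform the latter by means of \eqref{split}. With $w:=(u,v)$ this gives
\begin{equation*}
T(\xi)=\frac1{(N-p)!}\int_{\R^N}\hat\phi(u)\,e^{\ii\ell\sum(\xi_a-v_a)}\,\frac{Z(v|\xi)\,Y(w)}{C(-v)\,C(w)}\,\frac{\dd w}{(2\pi)^N}.
\end{equation*}
Insert a convergence factor $e^{-\varepsilon\sum w_b^2}$ and move all contours to $\R+\ii c/2$. Only the poles $v_a=\xi_b$ are crossed. Each of them contributes an integral of the same form in $v',\xi'$, with $Y(w)$ replaced by $Y(w',\xi_b)f(\xi',\xi_b)/f(w',\xi_b)$, and this function is holomorphic in the strip. Iterating and letting $\varepsilon\to0$, we find
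\begin{multline}\label{Texp}
T(\xi)=\sum_{\xi=\lambda\sqcup\zeta}\frac1{s!}\int_{(\R+\ii c/2)^{n}}\hat\phi(u)\,e^{\ii\ell\sum(\lambda_a-v_a)}\,\frac{Z(v|\lambda)}{C(-v)}\\
\times\frac{f(\lambda,\zeta)\,Y(w,\zeta)}{C(w)f(w,\zeta)}\,\frac{\dd w}{(2\pi)^n},
\end{multline}
where $s=|\lambda|$ and $n=p+s$. The factor on each line of \eqref{Texp} is square integrable in $w$, and as an element of $L^2$ it is continuous in $\xi$ down to the real axis. For the second factor this holds because, by the definition of $Y$, it is a finite sum of bounded multipliers times Fourier transforms of bounded functions of compact support. This justifies the limit $\varepsilon\to0$ and extends \eqref{Texp} to $\xi=k\setminus\kappa$.

Put $\alpha:=(\kappa,\lambda)$, so that $k=\alpha\sqcup\zeta$. By \eqref{slavnov} and Cramer's rule,
\begin{equation}\label{ratio}
\frac{f(\alpha,\zeta)\,Y(w,\zeta)}{f(w,\zeta)\,Y(k)}=\frac{h(w,\alpha)\det\bigl[\eta_a(w_b)-\mathfrak a(w_b)\eta_a(w_b-\ii c)\bigr]}{(\ii c)^n\,C(\alpha)\Delta_c(-\alpha)\Delta(w)},
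\end{equation}
where $\eta_a(z):=\sum_j(G^{-1})_{aj}\,\mathsf e(z-k_j)$ and $a$ runs over the indices of $\alpha$.

\smallskip
\emph{Step 2: the terms containing $\mathfrak a$ vanish.} Consider the term of \eqref{ratio} in which $\mathfrak a$ occurs in a nonempty set $U$ of columns. Put $z_b:=w_b-\ii c$ for $b\in U$ and $z_b:=w_b$ otherwise. We have
\begin{equation*}
\det[\eta_a(z_b)]=\frac{\Delta(z)P(z)}{\prod_{b,j}(z_b-k_j)(z_b-k_j+\ii c)},
\end{equation*}
with $P$ a polynomial of degree at most $2N-1-n$ in each variable. The zeros of $\mathfrak a$ cancel the poles at $w_b=k_j+\ii c$. So, apart from the factor $\Delta(z)/(\Delta_c(w)C(-v))$, the integrand in \eqref{Texp} is holomorphic for $\im w_b\geq c/2$. If the variables in $U$ are shifted by a common $\tau$ with $\im\tau\geq0$, it is
$O\bigl(e^{-(L-\ell)\im\tau}\prod_b|w_b|^{-2}\bigr)$.

The omitted factor is a product over pairs of variables. A pair inside or outside $U$ contributes a factor of modulus at most $1$ that does not depend on $\tau$. A pair $b\in U$, $b'\notin U$ contributes $\pm1$, $\pm(x-\ii c)/(x+\ii c)$ or $\pm x/(x+\ii c)$, where $x=w_b-w_{b'}$. These are bounded and holomorphic for $\im x\geq0$. The integral is thus holomorphic in $\tau$ and invariant under real shifts, hence constant. It tends to $0$ as $\tau\to\ii\infty$, so it vanishes.

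\smallskip
\emph{Step 3: expansion of the determinant.} The quantity $\det G\cdot\det[\eta_a(w_b)]$ is the determinant of $G$ with the columns belonging to $\alpha$ replaced by $(\mathsf e(w_b-k_j))_j$. We expand it in the diagonal entries $1/y_j$ of the other columns and use $\det G=\det(1-K\nu)/\prod_jy_j$. This gives
\begin{equation*}
\det[\eta_a(w_b)]=\sum_{\mu\subset\zeta}\frac{\prod_{k_j\in\alpha\cup\mu}y_j}{\det(1-K\nu)}\,\det\bigl[\,\mathsf e(w_b-\Lambda_j)\ \big|\ {-K(\mu_l-\Lambda_j)}\,\bigr].
\end{equation*}
Substitute this into \eqref{gammaT}--\eqref{ratio}, noting that $f(\kappa,k\setminus\kappa)f(\lambda,\zeta)=f(\kappa,\lambda)f(\alpha,\zeta)$ and $C(\alpha)=C(\kappa)f(\kappa,\lambda)C(\lambda)$. The result is the sum of the integrand of \eqref{series} over disjoint subsets $\kappa,\lambda,\mu$ of $k$, with weights $\prod y_j$. This integrand is symmetric in each of $\kappa$, $\lambda$ and $\mu$, and it vanishes when two entries of $(\kappa,\lambda,\mu)$ coincide. Hence $\gamma\phi=\Gamma_\ell(\rho_k)\phi$.

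\subsection{Convergence of the expansion}
By rescaling we assume in this subsection that $c=2$. For real $x$ let $V_j(x):=|x+\ii j|/|x+\ii(j+2)|$.

\begin{lemma}[Electrostatic Bound]\label{dipole:lem}
Consider $M\geq1$ points with positions $x_a\in\R$, heights $h_a\in\Z$ and signs $\epsilon_a=\pm1$, such that points of equal height have equal signs. Then
\begin{equation*}
\prod_{a<b}V_{|h_a-h_b|}(x_a-x_b)^{\epsilon_a\epsilon_b}\le5^MM^{M/4}.
\end{equation*}
\end{lemma}

\begin{proof}
Let $0<\delta\le1/2$. The factor $V_0$ occurs only with exponent $+1$, so we may replace it by the larger quantity $|x+\ii\delta|/|x+2\ii|$. We use the identity
\begin{equation*}
\log\frac{|x+\ii b|}{|x+\ii a|}=\int_0^\infty\cos(\theta x)\,(e^{-a\theta}-e^{-b\theta})\frac{\dd\theta}{\theta}\qquad(a,b>0).
\end{equation*}
With $q:=e^{-\theta}$ and $A_h:=\sum_{h_a=h}\epsilon_ae^{\ii\theta x_a}$, the logarithm of the modified product is
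\begin{equation*}
\frac M2\log\frac2\delta-\frac12\int_0^\infty\Bigl((1-q^2)\sum_{h,h'}q^{|h-h'|}A_h\overline{A_{h'}}-(1-q^\delta)\sum_h|A_h|^2\Bigr)\frac{\dd\theta}{\theta}.
\end{equation*}
The Toeplitz matrix $(q^{|h-h'|})$ is at least $(1-q)/(1+q)$. So the bracket is at least $\bigl((1-q)^2-(1-q^\delta)\bigr)\sum_h|A_h|^2$. This coefficient is nonnegative for $\theta\geq2$, where $2q\le q^{1/2}$. For $\theta\le2$ it is at least $\theta^2/6-\delta\theta$. As $\sum_h|A_h|^2\le M^2$, the integral is at least $-6\delta^2M^2$. Now take $\delta=1/(2\sqrt M)$.
\end{proof}

\begin{lemma}[Kernel Bounds]\label{kernel:lem}
Let $\lambda$ and $\Lambda=(\alpha,\mu)$ be real, and let the entries of $v$ and $w$ lie on $\R+\ii$. Put $m:=n+r\geq1$ and $d(z):=\min_j|z-\Lambda_j|$. Then
\begin{align}
|X(\lambda|v)|&\le2^s\prod_{a\le s}\sum_{b\le s}\frac1{|v_a-\lambda_b|},\label{bd1}\\
|X(w|\alpha;\mu)|&\le C_0^m\,m^{m/2}\prod_{b\le n}\Bigl(\frac{m^6}{d(w_b)}\Bigr)^\theta\qquad(0\le\theta\le1),\label{bd2}
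\end{align}
with an absolute constant $C_0$.
\end{lemma}

\begin{proof}
Split each column of $\det[\mathsf e(\lambda_b-v_a)]$ into its two terms and apply Cauchy's determinant formula. This gives
\begin{equation*}
C(-v)X(\lambda|v)=2^{-s}\sum_{\lambda'\subset\lambda}\pm\frac{\Delta(z)}{\Delta_c(\lambda)}\prod_af(\lambda',v_a),
\end{equation*}
where $z_b=\lambda_b$ on $\lambda'$ and $z_b=\lambda_b+2\ii$ otherwise. When a single $v_a$ tends to $\infty$, the sum tends to $0$ while $f(\lambda',v_a)\to1$. We may therefore replace each $f(\lambda',v_a)$ by $f(\lambda',v_a)-1$. On $\R+\ii$ we have $|f(\lambda_b,v_a)|=1$, so $|f(\lambda',v_a)-1|\le\sum_b2/|v_a-\lambda_b|$. Since $|\Delta(z)|\le|\Delta_c(\lambda)|$ and $|C(-v)|\geq1$, we obtain \eqref{bd1}.

It suffices to prove \eqref{bd2} for $\theta=0$ and $\theta=1$. Splitting the columns writes the determinant in \eqref{X} as a sum of $2^m$ Cauchy determinants $\pm\ii^m\det[1/(z_\beta-\Lambda_j)]$. The column of $w_b$ has $z_\beta=w_b$ (type $w_1$) or $z_\beta=w_b+2\ii$ (type $w_3$). The column of $\mu_l$ has $z_\beta=\mu_l\pm2\ii$ (type $\mu_\pm$). The modulus of the corresponding term of $X$ is $2^{-m}$ times a product over all pairs of variables. The factors, as functions of the difference of the real parts, are
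\begin{equation*}
\begin{array}{c|ccccc}
&\alpha&\mu_+&\mu_-&w_1&w_3\\\hline
\alpha&V_0&V_0&V_0&1/V_1&1\\
\mu_+&&V_0^2&V_0/V_2&1&V_1\\
\mu_-&&&V_0^2&1/V_1&1/V_3\\
w_1&&&&V_0&1\\
w_3&&&&&V_0
\end{array}
\end{equation*}
Enlarge the entry $(\mu_+,w_1)$ to $1/V_1$. The product then splits into two products as in Lemma \ref{dipole:lem}. In the first, $\alpha$ and $\mu_\pm$ have height $0$ and sign $+$, while $w_1$ has height $1$ and sign $-$. In the second, $w_3,\mu_+,\mu_-$ have heights $3,2,0$ and signs $+,+,-$. Together they involve at most $2m$ points, so the product is at most $5^{2m}(2m)^{m/2}$. This proves the case $\theta=0$. The same bound holds if some of the $w_b$ are left out of the product.

For $\theta=1$, consider the rational function $\Xi(w):=C(w)X(w|\alpha;\mu)$. Its only poles are at $w_b=\Lambda_j$ and $w_b=\Lambda_j-2\ii$, and it vanishes when any $w_b\to\infty$. Let $R_0:=10m(m+1)$. Among the intervals $[jR_0,(j+1)R_0)$, $0\le j\le n$, there is one, say $[R,R')$, that contains no $d(w_b)$. Note that $R'\le40m^3$. Call $w_b$ \emph{near} if $d(w_b)<R$ and \emph{far} otherwise.

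We represent $\Xi$ by Cauchy's formula in each far variable $w_b$, using the contour $\{z\mid d(z)=R+10mb\}$. This contour has length at most $2\pi mR'$, and its distance from $w_b$ is at least $10m\,d(w_b)/R'$. So each integration costs at most a factor $R'^2/d(w_b)$. An integration variable lies at distance at least $10m$ from all other variables. In each Cauchy term, its fewer than $m$ pair factors have the form $(x+a)/(x+b)$ with $|x|\geq10m$ and $|a|,|b|\le4$, so their product is at most $e^2$. The remaining factors, after division by $|C(w_{\mathrm{near}})|\le|C(w)|$, are those estimated above. This proves \eqref{bd2} with the product restricted to the far variables. For the near variables $40m^6/d(w_b)\geq1$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{gamma:prp}]
Take $\theta=1/26$ and $m=p+s+r$. Since $\int_{\R+\ii}d(v)^{-2}\dd v\le\pi m$, H\"older's inequality gives
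\begin{equation*}
\int_{\R+\ii}\frac1{|v-\lambda_b|}\Bigl(\frac{m^6}{d(v)}\Bigr)^\theta\dd v=O(m^{6\theta+\theta/2})=O(m^{1/4}).
\end{equation*}
Moreover $|\psi_\kappa(x)/C(\kappa)|\le p!$, the function $\hat\phi$ is integrable, and $\nu$ has mass at most $B$. By Lemma \ref{kernel:lem} and the inequality $m^j\le j!\,e^m$, the term $(s,r)$ of the sum in \eqref{series} is therefore bounded by
\begin{equation*}
\frac{C_1^{m+1}\,m^{m/2+5s/4}}{s!^2\,r!}\le\frac{C_2^{m+1}}{s!^{1/4}\,r!^{1/2}},
\end{equation*}
with constants depending only on $p,\phi,\ell,B$. So the sum converges uniformly in $x$ and $\rho$.

The integral over $u,v$ is bounded and continuous in $(\kappa,\lambda,\mu)$, and $\nu$ is continuous in $\rho$. Hence the sum is continuous in $\rho$. So is $\det(1-K\nu)$, by Hadamard's inequality. This determinant is positive, because the Schur test with the function $1+K*\rho$ shows that $K$ has norm at most $B/(1+B)$ on $L^2(\nu)$. Thus all matrix elements $\langle\phi',\Gamma_\ell(\rho)\phi\rangle$ are continuous on $\mathcal R_{\ell,B}$. On the dense set of the $\rho_k$ they are matrix elements of density matrices that lie in a compact set (Lemma \ref{energy:lem}). The proposition follows.
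\end{proof}

\subsection{Diagonal ensembles and their entropy}
For a density matrix $\sigma$ on the circle, let $\sigma^{\mathrm d}:=\sum_k\langle k|\sigma|k\rangle\,|k\rangle\langle k|$.

\begin{lemma}[Concentration of the Bethe Roots]\label{conc:lem}
Let $\sigma$ run through an admissible sequence with constant $B$. Then there is a measure $\rho$, which lies in $\mathcal R_{\ell,2B}$ for all $\ell$, such that $\tr\sigma\bar q_t\to\hat\rho(t)$ and $\rho_k\to\rho$ in probability. Moreover $\sigma^{\mathrm d}$ converges locally to $\Gamma(\rho):=(\Gamma_\ell(\rho))_{\ell>0}$, and $\Gamma(\rho)\in\mathcal E(\rho)$.
\end{lemma}

\begin{proof}
Let $J:=[0,1+t]$ and write $q_t=q'+q''$ with $q'':=q_t1_{\sN_J>M}$. By Lemma \ref{energy:lem}, $\tr\sigma_{[1+t]}\sN_J1_{\sN_J>M}\le\varepsilon_M$, where $\varepsilon_M\to0$. The operator $q'$ is bounded, so it self-averages to some number $o_M$. It follows that $\tr\sigma\bar q_t$ converges to a number $o(t)$ with $|o(t)-o_M|\le2\varepsilon_M$.

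Given $A>0$, let $U$ be the diagonal contraction supported on $\sN\le AL$ for which $U(\bar q_t-o(t))=|\bar q_t-o(t)|\,1_{\sN\le AL}$. The rotation average of $\sN_J$ is $(1+t)\sN/L$. The Cauchy--Schwarz inequality therefore gives $|\tr\sigma U\bar q''|\le2((1+t)A\varepsilon_M)^{1/2}$, while $\tr\sigma U(\bar q'-o_M)\to0$. We let $M\to\infty$ and note that $\operatorname{Prob}(N>AL)\le B/A$. This shows that $\hat\rho_k(t)\to o(t)$ in probability.

By Markov's inequality, $\rho_k\in\mathcal R_{\ell,A}$ with probability at least $1-B/A$. So the laws of $\rho_k$ are tight. Each limit law is carried by measures whose Fourier transform equals $o(t)$ at the positive rationals, and there is at most one such measure $\rho$. Hence $\rho_k\to\rho$ in probability, $\hat\rho=o$, and $\rho\in\mathcal R_{\ell,2B}$. By Proposition \ref{gamma:prp}, $\sigma^{\mathrm d}_{[\ell]}$ is the expectation of $\Gamma_\ell(\rho_k)$, so it tends to $\Gamma_\ell(\rho)$. Finally $\tr\sigma^{\mathrm d}\bar q_t=\tr\sigma\bar q_t$, which gives $\Gamma(\rho)\in\mathcal E(\rho)$ by Lemma \ref{energy:lem}.
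\end{proof}

\begin{lemma}[Maximal Entropy]\label{max:lem}
For $\rho$ as in Lemma \ref{conc:lem} and every $\omega\in\mathcal E(\rho)$, one has $s(\omega)\le s(\Gamma(\rho))<\infty$.
\end{lemma}

\begin{proof}
Finiteness follows from Lemma \ref{energy:lem}. For an integer $b\geq3$ choose $\chi\in C_c^\infty(0,b)$ with $0\le\chi\le1$, $|\chi'|\le2$, and $\chi=1$ on $[1,b-1]$. Apply to $\omega_b$ the second quantization of the isometry $g\mapsto\chi g\oplus(1-\chi^2)^{1/2}g$, and trace out the second component. The resulting state $\gamma^b$ agrees with $\omega$ on $[1,b-1]$. Its one- and two-body density matrices are those of $\omega_b$ multiplied by $\chi$ in each variable. So its particle number and energy in each unit interval are bounded independently of $b$. By the Araki--Lieb inequality and Lemma \ref{energy:lem},
\begin{equation*}
S(\gamma^b)\geq S(\omega_{b-2})-O(1)\geq b\,s(\omega)-O(1).
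\end{equation*}

The states $\sigma=(\gamma^b)^{\otimes n}$ on the circles of length $nb$ form an admissible sequence, with a constant $B$ independent of $b$. Let $\rho^b$ be the associated measure. The state $\sigma^{\mathrm d}$ is invariant under rotations, and $S(\sigma^{\mathrm d})\geq S(\sigma)=nS(\gamma^b)$. For an integer $\ell$ dividing $n$, subadditivity thus gives $S(\sigma^{\mathrm d}_{[\ell]})/\ell\geq S(\gamma^b)/b$. Letting $n\to\infty$, we obtain
\begin{equation*}
S(\Gamma_\ell(\rho^b))/\ell\geq s(\omega)-O(1/b).
\end{equation*}
For fixed $t$ we have $\hat\rho^b(t)=\hat\rho(t)+O(1/b)$, and all $\rho^b$ lie in the compact set $\mathcal R_{\ell,2B}$. Hence $\rho^b\to\rho$. By the continuity of $\Gamma_\ell$ and $S$, it follows that $S(\Gamma_\ell(\rho))\geq\ell\,s(\omega)$.
\end{proof}

These two lemmas prove part (i) of Theorem \ref{relax:thm}, for every $c>0$.

\subsection{The time evolution}\label{time:sec}
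We now exclude the countably many couplings for which Corollary \ref{res:cor} fails for some pair $(N,L_N)$. Let $\sigma_N(\tau)$ be the rotation average of the projection onto $e^{-\ii\tau\sH}\Psi_N$. Its mean over $[0,T]$ converges in trace norm, as $T\to\infty$, to the compression $\sigma_N^\infty$ of $|\Psi_N\rangle\langle\Psi_N|$ to the joint eigenspaces of $\sH$ and $\sP$. Each of these is spanned by at most two Bethe functions, so
\begin{equation}\label{dom}
\sigma_N^\infty\le2\,\sigma_N(0)^{\mathrm d}.
\end{equation}
The energy and the charges are conserved. Hence any sequence of mixtures of the states $\sigma_N(\tau)$ has a locally convergent subsequence, and its limit lies in $\mathcal E(\rho)$.

\begin{proof}[Proof of Theorem \ref{relax:thm} \emph{(ii)}]
Put $s_*:=s(\Gamma(\rho))$. We claim that for all $\ell\in\mathbb N$ and $\varepsilon>0$, the upper density of the set of times with $S(\sigma_N(\tau)_{[\ell]})\le(s_*-2\varepsilon)\ell$ tends to $0$ as $N\to\infty$. Given the claim, a diagonal argument produces sets $\mathcal T_N$ along which every local limit $\omega$ satisfies $S(\omega_\ell)\geq s_*\ell$ for all $\ell\in\mathbb N$. This proves (ii).

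Suppose the claim fails. Cover the compact convex set of Lemma \ref{energy:lem} by finitely many closed convex subsets on each of which $S$ varies by at most $\varepsilon\ell$. Then there are a number $\beta\in(0,1)$ and one such subset, on which $S\le(s_*-\varepsilon)\ell$, with the following property. For infinitely many $N$, it contains $\sigma_N(\tau)_{[\ell]}$ for a set of times of upper density greater than $\beta$.

Choose $T_N$ such that these times fill a fraction at least $\beta$ of $[0,T_N]$, and such that the mean of $\sigma_N(\tau)$ over $[0,T_N]$ is within $1/N$ of $\sigma^\infty_N$. Average $\sigma_N(\tau)$ over these times only, and let $\omega'\in\mathcal E(\rho)$ be a local limit of the averages. Then $s(\omega')\le s_*-\varepsilon$. By \eqref{dom} and Lemma \ref{conc:lem}, we also have $\beta\omega'\le2\Gamma(\rho)$. Hence
\begin{equation*}
\Gamma(\rho)=\tfrac\beta2\,\omega'+\bigl(1-\tfrac\beta2\bigr)\omega''\qquad\text{with}\quad\omega''\in\mathcal E(\rho).
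\end{equation*}
Since $s$ is affine, $s(\omega'')>s_*$. This contradicts Lemma \ref{max:lem}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{relax:thm} \emph{(iii)}]
Let $O$ act on $\F([0,\ell])$ with $\|O\|\le1$, and put $F_N(\tau):=\tr\sigma_N(\tau)\bar O$. By Chebyshev's inequality, compactness and a diagonal argument, it suffices to show that the time variance of $F_N$ tends to $0$ and its time mean tends to $\tr\Gamma_\ell(\rho)O$.

Decompose $\Psi_N=\sum_ip_i^{1/2}\Phi_i$ into orthonormal components $\Phi_i$ of different shapes, with internal energies $W_i$. Since $\bar O$ commutes with $\sP$,
\begin{equation*}
F_N(\tau)=\sum_{i,j}(p_ip_j)^{1/2}e^{\ii(W_i-W_j)\tau}\langle\Phi_i,\bar O\Phi_j\rangle .
\end{equation*}
By Corollary \ref{res:cor}, the frequencies with $i\neq j$ are nonzero and pairwise distinct. The time variance is therefore
\begin{equation}\label{variance}
\sum_{i\neq j}p_ip_j|\langle\Phi_i,\bar O\Phi_j\rangle|^2\le\max_ip_i\longrightarrow0 .
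\end{equation}

The time mean differs from $\tr\sigma_N(0)^{\mathrm d}\,\bar O$ only by the terms $\langle k^*|O(0)|k\rangle$ with $2\bar I\in\Z$ and $k^*\neq k$, that is, with $\operatorname{as}(k)>0$. Let $t\le1$ and $L>\ell+4$. The operator $q_t(a)$ commutes with $O(0)$ unless $a\in[-2,\ell]$. Hence $[L\bar q_t,O(0)]$ preserves the number $n$ of particles in $[-2,\ell+2]$, and has norm at most $4(\ell+2)n$ for given $n$. On the other hand, $L|\hat\rho_{k^*}(t)-\hat\rho_k(t)|=2|\sum_j\sin t(k_j-\bar k)|$. Taking the matrix element of the commutator gives
\begin{equation*}
\operatorname{as}(k)\,|\langle k^*|O(0)|k\rangle|\le2(\ell+2)(\ell+4)N/L .
\end{equation*}
So these terms contribute at most $\operatorname{Prob}\bigl(2\bar I\in\Z,\ 0<\operatorname{as}(k)\le M\bigr)+O(1/M)$, for any $M$. By Lemma \ref{conc:lem}, the time mean thus tends to $\tr\Gamma_\ell(\rho)O$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mott:cor}]
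The sequence is admissible, because $\Psi_N$ is a product over unit cells. Let $p_1,p_2,\dots$ be independent copies of a variable $p$ with the even density $|\hat\varphi|^2/2\pi$. On smooth functions supported away from the walls, $\sP$ and $\sH$ act as for free particles. So their joint moments in $\Psi_N$ are those of $\sum_{j\le N}p_j$ and $\sum_{j\le N}p_j^2$. By the method of moments, $(W_I-N\,\mathbb Ep^2)/\sqrt N$ tends in law to a nondegenerate Gaussian. The largest probability of a shape therefore tends to $0$.

Put $\sQ_t:=L\bar q_t$. Suppose that $g$ is supported where all particles are more than $t$ apart. If $x+te_j$ is not ordered, then two or more consecutive coordinates of it lie in an interval of length $t$. Lemma \ref{local:lem}, applied to these variables, shows that the corresponding term of \eqref{qaction} vanishes. So $\sQ_t$ acts on $g$ as for free particles, and by reflection so does $\sQ_t^*$. For $t=N^{-1/12}$, each fixed joint moment of $\sP,\sQ_t,\sQ_t^*$ thus eventually equals that of $\sum p_j$ and $\sum e^{\pm\ii tp_j}$. Consequently
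\begin{equation*}
\sum_j\sin t(k_j-\bar k)=\im\bigl(e^{-\ii t\sP/N}\sQ_t\bigr)=\im\sQ_t-t\,\mathbb E(\cos tp)\,\sP+O(1)
\end{equation*}
in probability. As $t\to0$, the variable $t^{-3}\bigl(\sin tp-tp\,\mathbb E\cos tp\bigr)$ converges with all its moments to $(3p\,\mathbb Ep^2-p^3)/6$. So the displayed sum, divided by $t^3\sqrt N=N^{1/4}$, tends in law to a nondegenerate Gaussian. Hence $\operatorname{as}(k)\to\infty$ in probability, and Theorem \ref{relax:thm} (iii) applies.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ax} J. Ax, On Schanuel's conjectures, \emph{Ann. of Math.} \textbf{93} (1971), 252--268.

\bibitem{CCR} A.~C. Cassidy, C.~W. Clark, and M. Rigol, Generalized thermalization in an integrable lattice system, \emph{Phys. Rev. Lett.} \textbf{106} (2011), 140405.

\bibitem{CE} J.-S. Caux and F.~H.~L. Essler, Time evolution of local observables after quenching to an integrable model, \emph{Phys. Rev. Lett.} \textbf{110} (2013), 257203.

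\bibitem{DWBC} J. De Nardis, B. Wouters, M. Brockmann, and J.-S. Caux, Solution for an interaction quench in the Lieb--Liniger Bose gas, \emph{Phys. Rev. A} \textbf{89} (2014), 033601.

\bibitem{vD} J.~F. van Diejen, Gaudin's determinantal norm formula and Hall--Littlewood polynomials, arXiv:2611.30987.

\bibitem{Dor} T.~C. Dorlas, Orthogonality and completeness of the Bethe Ansatz eigenstates of the nonlinear Schroedinger model, \emph{Comm. Math. Phys.} \textbf{154} (1993), 347--376.

\bibitem{EMP} F.~H.~L. Essler, G. Mussardo, and M. Panfil, Generalized Gibbs ensembles for quantum field theories, \emph{Phys. Rev. A} \textbf{91} (2015), 051602.

\bibitem{Gau} M. Gaudin, \emph{The Bethe Wavefunction}, Cambridge University Press, 2014.

\bibitem{GEF} M. Gluza, J. Eisert, and T. Farrelly, Equilibration towards generalized Gibbs ensembles in non-interacting theories, \emph{SciPost Phys.} \textbf{7} (2019), 038.

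\bibitem{GA1} G. Goldstein and N. Andrei, Equilibration and generalized GGE in the Lieb Liniger gas, arXiv:1309.3471.

\bibitem{GA2} G. Goldstein and N. Andrei, Correlation functions of the Lieb--Liniger gas and the LeClair--Mussardo formula, arXiv:1507.00077.

\bibitem{GS} E. Gutkin and B. Sutherland, Completely integrable systems and groups generated by reflections, \emph{Proc. Natl. Acad. Sci. USA} \textbf{76} (1979), 6057--6059.

\bibitem{HO} G.~J. Heckman and E.~M. Opdam, Yang's system of particles and Hecke algebras, \emph{Ann. of Math.} \textbf{145} (1997), 139--173.

\bibitem{IM} T. Ishii and T. Mori, Strong eigenstate thermalization within a generalized shell in noninteracting integrable systems, arXiv:1810.00625.

\bibitem{KWW} T. Kinoshita, T. Wenger, and D.~S. Weiss, A quantum Newton's cradle, \emph{Nature} \textbf{440} (2006), 900--903.

\bibitem{KKMST} N. Kitanine, K. Kozlowski, J.~M. Maillet, N.~A. Slavnov, and V. Terras, On correlation functions of integrable models associated to the six-vertex $R$-matrix, \emph{J. Stat. Mech.} (2007), P01022.

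\bibitem{Kor} V.~E. Korepin, Calculation of norms of Bethe wave functions, \emph{Comm. Math. Phys.} \textbf{86} (1982), 391--418.

\bibitem{KBI} V.~E. Korepin, N.~M. Bogoliubov, and A.~G. Izergin, \emph{Quantum Inverse Scattering Method and Correlation Functions}, Cambridge University Press, 1993.

\bibitem{LL} E.~H. Lieb and W. Liniger, Exact analysis of an interacting Bose gas. I, \emph{Phys. Rev.} \textbf{130} (1963), 1605--1616.

\bibitem{Ons} L. Onsager, Electrostatic interaction of molecules, \emph{J. Phys. Chem.} \textbf{43} (1939), 189--196.

\bibitem{PK} T. Palmai and R.~M. Konik, Quasi-local charges and the generalized Gibbs ensemble in the Lieb--Liniger model, arXiv:1710.11289.

\bibitem{Poz} B. Pozsgay, Mean values of local operators in highly excited Bethe states, \emph{J. Stat. Mech.} (2011), P01011.

\bibitem{Rei} P. Reimann, Foundation of statistical mechanics under experimentally realistic conditions, \emph{Phys. Rev. Lett.} \textbf{101} (2008), 190403.

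\bibitem{RDYO} M. Rigol, V. Dunjko, V. Yurovsky, and M. Olshanii, Relaxation in a completely integrable many-body quantum system, \emph{Phys. Rev. Lett.} \textbf{98} (2007), 050405.

\bibitem{ST} N. Shiraishi and H. Tasaki, Nature abhors a vacuum: a simple rigorous example of thermalization in an isolated macroscopic quantum system, \emph{J. Stat. Phys.} \textbf{191} (2024), 82.

\bibitem{Sho} A.~J. Short, Equilibration of quantum systems and subsystems, \emph{New J. Phys.} \textbf{13} (2011), 053009.

\bibitem{Sla} N.~A. Slavnov, Calculation of scalar products of wave functions and form factors in the framework of the algebraic Bethe ansatz, \emph{Theoret. and Math. Phys.} \textbf{79} (1989), 502--509.

\bibitem{Weh} A. Wehrl, General properties of entropy, \emph{Rev. Mod. Phys.} \textbf{50} (1978), 221--260.

\bibitem{YY} C.~N. Yang and C.~P. Yang, Thermodynamics of a one-dimensional system of bosons with repulsive delta-function interaction, \emph{J. Math. Phys.} \textbf{10} (1969), 1115--1122.

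\end{thebibliography}

\end{document}
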